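\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{The sharp growth constant in a theorem of Franks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Franks, a Hamiltonian diffeomorphism $\phi$ of the two-sphere with at least three fixed points has infinitely many periodic orbits. We show that, on the sphere of area one, it has at least $(\frac{6}{\pi^2}\|\phi\|-o(1))T^2$ orbits of period at most $T$, where $\|\phi\|$ is the Hofer norm. With no assumption on the number of fixed points, the same bound holds with $\|\phi\|$ replaced by the Hofer distance from $\phi$ to the conjugates of the rotation determined by the mean index of any one fixed point. The constant $6/\pi^2$ is optimal in both statements.
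\end{abstract}

\maketitle

\section{Introduction}

Give $S^2$ the round area form of total area one, written $\omega=ds\wedge d\theta$ in cylindrical coordinates $(s,\theta)\in[0,1]\times\R/\Z$. For irrational $\alpha$, the rotation $R_\alpha(s,\theta)=(s,\theta+\alpha)$ has no periodic points besides the poles. If the angle varies with $s$ over an interval of length $w$, then each of its rational values produces periodic points, and about $\frac{3}{\pi^2}wT^2$ of these values have denominator at most $T$. So a map in this family which is far from the rotations has many periodic orbits. We prove that this is true of all Hamiltonian diffeomorphisms of $S^2$, and we find the best constant. The qualitative form of the principle is the following.

\begin{thm}[\cite{f92,f96,ckrtz}]\label{franks}
A Hamiltonian diffeomorphism of $S^2$ with finitely many periodic points has exactly two, $P$ and $Q$. They are nondegenerate elliptic fixed points, their mean indices are irrational, and $\Delta(P)+\Delta(Q)=0 \bmod 4$.
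\end{thm}

The first assertion is due to Franks, who proved it for area preserving homeomorphisms. The statement above is the main theorem of Collier, Kerman, Reiniger, Turmunkh and Zimmer \cite{ckrtz}, whose proof is symplectic. Shelukhin \cite{sh} has since proved a homological version in higher dimensions.

On the quantitative side, Franks and Handel \cite{fh03} and Le Calvez \cite{lc} obtained lower bounds for the growth of periodic points. The number of orbits grows at least quadratically in the presence of a twist, by Neumann \cite{ne} (see also Bramham and Hofer \cite{bh}). Albach \cite{al} proved quadratic growth for every area preserving homeomorphism of the open annulus which is isotopic to the identity and has a periodic point. These results give the exponent, but do not relate the coefficient of $T^2$ to the size of the map.

Let $N_\phi(T)\in\Z\cup\{\infty\}$ be the number of periodic orbits of $\phi$ with minimal period at most $T$, and set
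$$
\tau(\phi)=\liminf_{T\to\infty}\frac{N_\phi(T)}{T^2}.
$$
Denote Hofer's norm and metric by $\|\cdot\|$ and $d$, and the conjugacy class of $R_\alpha$ in the Hamiltonian group by $\CC_\alpha$. All diffeomorphisms are $C^\infty$, and no nondegeneracy is assumed.

\begin{thm}\label{main}
For every Hamiltonian diffeomorphism $\phi$ of $(S^2,\omega)$ and every fixed point $Q$ of $\phi$,
\begin{equation}\label{ineq1}
\tau(\phi)\ \ge\ \frac{6}{\pi^2}\,d\big(\phi,\CC_{\Delta(Q)/2}\big).
\end{equation}
If $\phi$ has at least three fixed points, then
\begin{equation}\label{ineq2}
\tau(\phi)\ \ge\ \frac{6}{\pi^2}\,\|\phi\|.
\end{equation}
\end{thm}

The constant cannot be raised. This remains so if one uses the upper limit, restricts to nondegenerate maps, or measures the distance to all rotations at once.

\begin{thm}\label{sharp}
Let $\eps>0$ and $0<w\le\frac12$. There are Hamiltonian diffeomorphisms $\phi$ and $\phi'$ of $S^2$, all of whose iterates are nondegenerate, such that:
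\begin{itemize}
\item[(i)] $\phi$ has at least three fixed points, $\big|\|\phi\|-w\big|<\eps$, and
$$\limsup_{T\to\infty} N_\phi(T)/T^2\le\tfrac{6}{\pi^2}w+\eps;$$
\item[(ii)] $0<\limsup_{T\to\infty} N_{\phi'}(T)/T^2\le(\frac{6}{\pi^2}+\eps)\inf_\alpha d(\phi',\CC_\alpha)$.
\end{itemize}
\end{thm}

Theorem \ref{franks} is contained in the case $\tau=0$.

\begin{cor}\label{zero}
If $\tau(\phi)=0$, then $\phi$ has exactly two periodic points $P$ and $Q$, these have the properties listed in Theorem \ref{franks}, and $\phi$ is a Hofer limit of conjugates of $R_{\Delta(Q)/2}$.
\end{cor}

\begin{rem}
In contrast to \cite{ckrtz}, we use two-dimensional dynamics freely, so this is not an independent proof of Franks' theorem. Smoothness enters through the theorems of Katok and Yomdin and through the boundedness of winding numbers. We prove nothing here about homeomorphisms.
\end{rem}

\subsection{On the proof of Theorem \ref{main}}
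The two sides of \eqref{ineq1} are compared through the mean actions of the invariant measures of $\phi$. We first show that the spread of these actions is at least $d(\phi,\CC_{\Delta(Q)/2})$. For this we move almost all of the area into a small disc about $Q$, on which the dynamics has been replaced by a rotation. The argument combines the averaging behind the contact type criterion of \cite{mc} with the description of Hofer's metric by closed two-forms on fibrations \cite{po}. It is modeled on the inflation procedure of Lalonde and McDuff.

If $\tau(\phi)$ is finite, then $\phi$ has zero entropy, and the theory of Franks and Handel \cite{fh12} and Le Calvez and Tal \cite{lt} applies. We show that a gap between the actions of two periodic orbits is accounted for by twisting in periodic annuli. An annulus of period $q$ which accounts for an amount $c$ has a rotation interval of length $q^2c$. It therefore contains about $\frac{6}{\pi^2}q^2c\,(T/q)^2$ or more orbits of period at most $T$. The cancellation of $q$ is the reason for the universal constant. Finally, we approximate the action of any ergodic measure by those of periodic orbits.

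Several earlier works are close to these steps. Deng and Xia \cite{dx} showed that a difference of actions forces periodic orbits on the annulus. The annuli of \cite{fh12} are applied to the mean action spectrum in \cite{acps}, and to \emph{lower} bounds for Hofer's norm in \cite{as}. Mean actions of pseudo-rotations are computed in \cite{blp}, and those of disc maps without horseshoes are studied in \cite{ama}. Our last step, Proposition \ref{approx}, is of the same kind as the results of these two papers, and we claim no priority for it. We prove it in the form we need.

\section{Background material, definitions and conventions}

\subsection{Hofer's metric}
A Hamiltonian $H\colon\R/\Z\times S^2\to\R$ defines a vector field by $i_{X_H}\omega=-dH_t$, with flow $\phi^t_H$. Write $\osc=\max-\min$. Then $\|\phi\|$ is the infimum of $\int_0^1\osc H_t\,dt$ over all $H$ with $\phi^1_H=\phi$. The formula $d(\phi,\psi)=\|\phi^{-1}\psi\|$ defines a bi-invariant nondegenerate metric \cite{lm,po}, and $d(\phi^1_H,\phi^1_{H+G})\le\osc G$. Every diffeomorphism of $S^2$ preserving $\omega$ is Hamiltonian.

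\subsection{The mean index}\label{index}
Identify $S^2$ with $\C\cup\{\infty\}$ by $s=|x|^2/(1+|x|^2)$ and $\theta=\frac1{2\pi}\arg x$. Given $\phi$ and a fixed point $Q$, we conjugate by an isometry so that $Q=\infty$. After composing an isotopy with a loop of isometries, we may write $\phi=\phi^1_H$ with $H_t(Q)=0$ and $dH_t(Q)=0$. Put $\phi_t=\phi^t_H$. Since $X_H$ vanishes at $\infty$, it is globally Lipschitz on $\C$.

The function $d\theta(X_H)$ extends continuously to $s=1$, where it is a smooth function $v_Q(t,\theta)$ determined by the linearized flow. From now on $\alpha\in\R$ denotes the rotation number of $\dot\theta=v_Q(t,\theta)$. Up to one overall sign convention, $\Delta(Q)=-2\alpha \bmod 4$, and the mean index of a fixed point in $\C$ is twice the rotation number of the linearized flow in the standard frame, modulo $4$. The sign is immaterial, since $\CC_\alpha=\CC_{-\alpha}$.

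\subsection{Winding numbers and action}
For distinct $x,y\in\C$, let $W_n(x,y)$ be the variation of $\frac1{2\pi}\arg(\phi_t x-\phi_t y)$ over $0\le t\le n$. The Lipschitz bound gives $|W_n|\le Cn$. Put $\ell(x,y)=\lim W_n(x,y)/n$ when the limit exists, and $\ell(x,Q)=\ell(Q,x)=\alpha$.

On $Y=\R/\Z\times S^2$, the vector field $X=\partial_t+X_H$ spans the kernel of $\Omega=\omega-dH\wedge dt$. Away from the circle $\Gamma=\R/\Z\times\{Q\}$ we have $\Omega=d\Lambda$, where $\Lambda=s\,d\theta-H\,dt$. For $x\in\C$ put $A(x)=\int_0^1\Lambda(X)(t,\phi_tx)\,dt$. The \emph{mean action} of a $\phi$-invariant probability measure $\mu$ is
$$
a(\mu)=\int_\C A\,d\mu+\alpha\,\mu(\{Q\}).
$$
For a periodic orbit $O$, we write $a(O)$ for the mean action of its uniform measure.

Action is average winding \cite{gg,be}:
\begin{equation}\label{actwind}
\sum_{i=0}^{n-1}A(\phi^ix)=\int W_n(x,y)\,\omega(y).
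\end{equation}
Indeed, let $\vartheta=\frac1{2\pi}\arg(x-y)$. Cauchy's formula on the circles $|y|=\mathrm{const}$ gives $\int d_x\vartheta\;\omega(y)=s\,d\theta$. Stokes' theorem gives $\int d_y\vartheta(X_H)\,\omega(y)=\int dH_t\wedge d_y\vartheta=-H_t(x)$. Now integrate along the trajectory of $x$.

\subsection{Results from two-dimensional dynamics}
\emph{Discs} and \emph{annuli} in $S^2$ are open sets, with no condition on the frontier. A set is \emph{periodic} if some iterate of $\phi$ maps it onto itself. By Brouwer's theorem, an orientation preserving homeomorphism of a disc with a recurrent point has a fixed point. So every $\phi^m$-invariant disc meets $\Fix(\phi^m)$. In particular, $\phi$ has a fixed point in $\C$.

\begin{thm}[Poincar\'e--Birkhoff; see \cite{ne,f88}]\label{pb}
Let $G$ be a homeomorphism of the closed annulus, isotopic to the identity, which preserves a finite nonatomic measure of full support giving no mass to the boundary. For each reduced fraction $p/k$ strictly between the boundary rotation numbers of a lift, $G$ has at least two distinct orbits of minimal period $k$ and rotation number $p/k$.
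\end{thm}

\begin{thm}[\cite{fh12,lt}]\label{fh}
Suppose that $\phi$ has zero topological entropy and that each set $\Fix(\phi^m)$ is finite.
\begin{itemize}
\item[(i)] For each periodic point $z\in\C$, the function $\rho_z=\ell(z,\cdot)$ is defined on all of $\C\smallsetminus\{z\}$. It extends continuously to $S^2$, with $\rho_z(Q)=\alpha$ and with $\rho_z(z)$ the rotation number of the linearized flow at $z$.
\item[(ii)] For each $m$, the maximal $\phi^m$-invariant annuli in $S^2\smallsetminus\Fix(\phi^m)$ are pairwise disjoint. Their union contains every recurrent point which is not in $\Fix(\phi^m)$.
\end{itemize}
\end{thm}

Part (i) is the statement that the rotation number of a conservative zero entropy diffeomorphism of the closed annulus exists everywhere and is continuous (\cite[Theorem 1.5]{fh12}, \cite[Theorem A]{lt}), applied to an iterate of $\phi$ blown up at $z$ and $Q$. Part (ii) is contained in \cite[Theorem 1.2]{fh12} if $\phi$ has at least three periodic points, and is trivial if it has two.

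We also use two facts about smooth surface diffeomorphisms. If the entropy is positive, then some iterate has a horseshoe \cite{ka}. If it is zero, then the lengths of the iterates of a smooth closed curve grow subexponentially \cite{yo}.

\section{Proof of Theorem \ref{main}}

\subsection{From actions to the Hofer distance}
This step applies to every $\phi$.

\begin{prop}\label{hofer}
If $a_-\le a(\mu)\le a_+$ for all ergodic $\mu$, then $d(\phi,\CC_\alpha)\le a_+-a_-$.
\end{prop}

\begin{proof}
Fix $\eps>0$ and write $J_k=[a_--k\eps,a_++k\eps]$.

\smallskip\noindent\emph{Step 1: an angle near $Q$.}
Let $\theta_r\in\R$ be the value at time $t+r$ of the solution of $\dot\theta=v_Q$ through $(t,\theta)$, and put
$$
\Theta(t,\theta)=\frac1N\int_0^N(\theta_r-\alpha r)\,dr .
$$
Then $\Theta-\theta$ is a smooth function on the torus, and $\partial_\theta\Theta>0$. The derivative of $\Theta$ along solutions is $(\theta_N-\theta_0)/N$, which tends uniformly to $\alpha$. So for large $N$ the closed form $\beta=d\Theta-\alpha\,dt$ on $\{0<s<1\}$ satisfies $|\beta(X)|<\eps$ for $s$ near $1$. Choose a cutoff function $\chi_0(s)\in[0,1]$, supported in this range, which equals $1$ near $s=1$.

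\smallskip\noindent\emph{Step 2: averaging the primitive.}
The form
$$
\zeta_0=\Lambda+d\big(\chi_0(\Theta-\theta)\big)-\chi_0\beta
$$
equals $(s-1)d\theta+(\alpha-H)dt$ near $\Gamma$. It is therefore smooth on $Y$, and $\zeta_0(X)=\alpha$ on $\Gamma$. The function $\chi_0(\Theta-\theta)$ and its derivative along $X$ are bounded on $Y\smallsetminus\Gamma$. Hence the integral of $\zeta_0(X)$ against any $X$-invariant probability measure lies in $J_1$. It follows that the average of $\zeta_0(X)$ along the flow, over a sufficiently long fixed time, takes all its values in $J_2$. This average has the form $\zeta_0(X)+df(X)$ with $f\in C^\infty(Y)$. So $\zeta=\zeta_0+df$ satisfies
$$
d\zeta=\Omega-\chi_0'\,ds\wedge\beta,\qquad \zeta(X)\in J_2 .
$$

\smallskip\noindent\emph{Step 3: the model.}
For small $\delta>0$, let $\chi(s)$ be nondecreasing, equal to $0$ for $s\le1-\delta$ and to $1$ for $s\ge1-\delta/2$. Let $\chi_1(s)\in[0,1]$ equal $1$ on $[1-\delta,1-\delta/2]$ and vanish near $0$ and $1$. Put
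$$
\Theta_1=\theta+\chi_1(\Theta-\theta),\qquad \Sigma=ds\wedge(d\Theta_1-\alpha\,dt),\qquad \eta=\zeta+(\chi_0-\chi)\beta .
$$
The forms $\Sigma$ and $\eta$ are smooth on $Y$. We have $d\eta=\Omega-\chi'\Sigma$ and $\eta(X)\in J_3$. On each fibre $\{t\}\times S^2$, the closed form $\Sigma$ restricts to the area form $j\omega$, where $j=\partial_\theta\Theta_1>0$.

Let $Z$ span the kernel of $\Sigma$, with $dt(Z)=1$. On the support of $\chi'$,
$$
Z=\partial_t+\frac{\alpha-\partial_t\Theta}{\partial_\theta\Theta}\,\partial_\theta,\qquad \beta(Z)=0,\qquad\eta(Z)=\zeta(Z).
$$
The vector fields $\partial_\theta$ and $X_H$ vanish on $\Gamma$, so $Z-X$ tends uniformly to zero on this support as $\delta\to0$. Since $\zeta$ does not depend on $\delta$, we can fix $\delta$ so that $\eta(Z)\in J_3$ on the support of $\chi'$.

For $0<\lambda<1$ put $\varrho=(1-\lambda)\chi'+\lambda$ and $\Omega_1=\varrho\Sigma$. This is the pullback of $\omega-d(\alpha s)\wedge dt$ by
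$$
(t,s,\theta)\mapsto\Big(t,\int_0^s\varrho,\ \Theta_1\Big).
$$
This map is a diffeomorphism of $Y$, because $\varrho$ is constant and $\Theta_1=\theta$ near the poles.

\smallskip\noindent\emph{Step 4: the deformation.}
Both $\Omega$ and $\Sigma$ have integral one over a fibre, so $\Omega-\Sigma=d\eta'$ for some $\eta'$. Then $\Omega-\Omega_1=d\eta_\lambda$, where $\eta_\lambda=(1-\lambda)\eta+\lambda\eta'$. For $r\in[0,1]$, the form $\Omega_r=(1-r)\Omega+r\Omega_1$ is positive on the fibres. Since $\Omega$ and $\Sigma$ are the contractions of $dt\wedge\omega$ with $X$ and $jZ$, the kernel of $\Omega_r$ is spanned by
$$
X_r=\frac{(1-r)X+r\varrho jZ}{(1-r)+r\varrho j}.
$$
The functions $g_r=\eta_\lambda(X_r)$ are bounded independently of $r$ and $\lambda$. For fixed $r<1$, they converge uniformly as $\lambda\to0$ to a pointwise convex combination of $\eta(X)$ and $\eta(Z)$, in which $\eta(Z)$ has weight zero where $\chi'=0$. This limit takes values in $J_3$. By dominated convergence, we can fix $\lambda$ so that
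$$
\int_0^1\osc g_r\,dr\le a_+-a_-+7\eps .
$$

Let $V_r$ be the vector field tangent to the fibres for which $i_{V_r}\Omega_r-\eta_\lambda$ vanishes on the fibres. Evaluating on $X_r$ shows that this form is $-g_r\,dt$. The flow $\Psi_r$ of $V_r$ therefore satisfies $\partial_r(\Psi_r^*\Omega_r)=-d(g_r\circ\Psi_r)\wedge dt$. Thus
$$
\Psi_1^*\Omega_1=\omega-d(H+G)\wedge dt,\qquad G=\int_0^1g_r\circ\Psi_r\,dr .
$$
By Step 3, a diffeomorphism of $Y$ preserving each fibre identifies this form with $\omega-d(\alpha s)\wedge dt$. Its restriction to $t=0$ preserves $\omega$ and conjugates $\phi^1_{H+G}$ to $R_\alpha$. Hence $d(\phi,\CC_\alpha)\le\osc G\le a_+-a_-+7\eps$.
\end{proof}

\subsection{An assumption and two lemmas on periodic domains}
There is nothing to prove if $\tau(\phi)=\infty$. \textbf{For the rest of this section we assume that $\tau(\phi)<\infty$.} Then each $\Fix(\phi^m)$ is finite and no iterate has a horseshoe. So $\phi$ has zero entropy, and Theorem \ref{fh} applies.

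\begin{lem}\label{disc}
Let $B\subset S^2$ be a periodic disc. Let $x\in B$ be recurrent, let $x'\in B$ be periodic, and let $y,y'\notin B$. Then
\begin{equation}\label{cross}
\ell(x,y)-\ell(x,y')=\ell(x',y)-\ell(x',y')
\end{equation}
whenever the four terms are defined. Consequently, for periodic points $z,z'\in\C\smallsetminus B$:
\begin{itemize}
\item[(a)] if $Q\notin B$, then $\rho_z$ is a rational constant on $B$;
\item[(b)] if $Q\in B$, then $\rho_z=\rho_{z'}$ on $B$.
\end{itemize}
\end{lem}

\begin{proof}
Let $b(x,x',y,y')$ be the variation of $\frac1{2\pi}\arg\frac{\xi-y}{\xi-y'}$ as $\xi$ moves from $x'$ to $x$ in $B$. If $y$ or $y'$ is $\infty$, omit the corresponding factor. The number $b$ is independent of the path. It is bounded when $x$ and $x'$ lie in a compact subset of $B$, uniformly in $y,y'\notin B$.

If $\phi^n(B)=B$, then carrying the path along the isotopy shows that $\phi^n$ changes $b$ by
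$$
W_n(x,y)-W_n(x,y')-W_n(x',y)+W_n(x',y'),
$$
where terms involving $Q$ are omitted. By recurrence, this is bounded along a sequence $n\to\infty$, which gives \eqref{cross}. For (a) take $y=z$ and $y'=Q$, and note that the winding rate of two periodic points is rational. For (b) take $x'=Q$. In both cases use the density of recurrent points and the continuity of the functions $\rho_z$.
\end{proof}

\begin{lem}\label{atk}
Let $\phi^m$ fix $z\in\C$ and preserve an annulus $U$ which separates $z$ from $Q$. If $\{x\in U: m\rho_z(x)\in\Z\}$ has positive mass for some $\phi^m$-invariant probability measure, then $\phi^m$ has a fixed point in $U$.
\end{lem}

\begin{proof}
Take an ergodic measure carried by this set. For a suitable lift of $\phi^m$ to the universal cover of $U$, the angular displacement about $z$ is bounded and has mean zero. By Atkinson's recurrence theorem for cocycles of mean zero \cite{at}, this lift has a recurrent point. By Brouwer's theorem it has a fixed point.
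\end{proof}

\subsection{Counting periodic orbits}
Set $\rho_Q\equiv\alpha$. For a periodic orbit $O$, put $L_O=\frac1{|O|}\sum_{z\in O}\rho_z$. This function is continuous and $\phi$-invariant, and $L_O(Q)=\alpha$. By \eqref{actwind}, $a(O)=\int\rho_z\,\omega$ for each $z\in O$.

\begin{prop}\label{count}
For any two periodic orbits $O$ and $O'$,
$$
\tau(\phi)\ \ge\ \frac6{\pi^2}\max(L_O-L_{O'})\ \ge\ \frac6{\pi^2}\big(a(O)-a(O')\big).
$$
\end{prop}

\begin{proof}
The second inequality holds because $S^2$ has area one. Put $L=L_O-L_{O'}$, so that $L(Q)=0$. We may assume that $M=\max L$ is positive. Fix a point $y_1$ with $L(y_1)=M$.

For $0<c<M$, let $K_c$ be the component of $\{L\le c\}$ containing $Q$. Let $D_c$ be the component of $S^2\smallsetminus K_c$ containing $y_1$; it is a disc in $\C$. Points of $K_c$ where $L<c$ are interior to $K_c$. Hence $L=c$ on $\partial D_c$, and $\overline{D_{c'}}\subset D_c$ for $c<c'$. The set $K_c$ is $\phi$-invariant, so the iterates of $D_c$ are equal or disjoint. There are finitely many of them, say $q(c)$, and $q(c)$ is nondecreasing in $c$.

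It follows that $(0,M)$ can be filled, up to arbitrarily small length, by finitely many disjoint intervals $[c_1,c_2]$ on each of which $q=q(c)$ and $D_c\cap(O\cup O')$ are constant. Since $L$ is constant on orbits, it suffices to find for each such interval
\begin{equation}\label{local}
\Big(\frac6{\pi^2}(c_2-c_1)-o(1)\Big)T^2
\end{equation}
orbits of period at most $T$ on which $c_1<L<c_2$.

The set $E=\bigcap_{c<c_2}\overline{D_c}=\bigcap_{c<c_2}D_c$ is a continuum with connected complement, and it contains $D_{c_2}$. So $U=D_{c_1}\smallsetminus E$ is an annulus, invariant under $G=\phi^q$. Choose a fixed point $z$ of $G$ in $D_{c_2}$. Each $z'\in O\cup O'$ lies either in $E$ or outside $D_{c_1}$. By Lemma \ref{disc}, $\rho_{z'}=\rho_z$ on $U$ in the first case, and $\rho_{z'}$ is constant on $U$ in the second. Therefore
$$
L=\sigma\rho_z+\mathrm{const}\quad\text{on }U,\qquad
\sigma=\frac{|O\cap D_{c_1}|}{|O|}-\frac{|O'\cap D_{c_1}|}{|O'|}.
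$$
Each of the two fractions is $0$ or $1/q$. The annulus $U$ contains $\partial D_c$ for $c_1<c<c_2$, so $L$ is not constant on it. Thus $\sigma=\pm1/q$, and a lift of $G|_U$ has rotation number
\begin{equation}\label{rot}
q\rho_z=\pm q^2L+\mathrm{const}.
\end{equation}

Both complementary components of $U$ have interior points, so the prime end compactification of $U$ is a closed annulus, to which $G$ extends. We have $\bigcap_{c>c_1}K_c=K_{c_1}$, and hence $\bigcup_{c>c_1}D_c=D_{c_1}$. So the compact $G$-invariant sets $\partial D_c$ tend to one end of $U$ as $c\downarrow c_1$. They tend to the other end as $c\uparrow c_2$. Invariant measures on them accumulate on invariant measures on the two boundary circles. The rotation number of a measure compactly supported in $U$ does not depend on the angular coordinate used, and on the closed annulus it is continuous in the measure. So the boundary rotation numbers are the values of \eqref{rot} at $L=c_1$ and $L=c_2$.

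The open interval between these numbers has length $q^2(c_2-c_1)$. The number of reduced fractions in it with denominator at most $T/q$ is
$$
\Big(\frac3{\pi^2}q^2(c_2-c_1)+o(1)\Big)(T/q)^2 .
$$
For each of them, Theorem \ref{pb} gives two orbits of $G$. These lie in $U$, since their rotation numbers differ from those of the boundary. By \eqref{rot}, $c_1<L<c_2$ on them. The sets $U,\phi(U),\dots,\phi^{q-1}(U)$ are disjoint, so distinct orbits of $G$ in $U$ lie in distinct orbits of $\phi$. These have period at most $T$, and \eqref{local} follows.
\end{proof}

\subsection{A four-point condition}
It remains to pass from periodic orbits to ergodic measures. The difficulty is that two points with the same irrational rotation number about $z$ might wind about each other at a different rate. We exclude this using a signed form of the four-point condition for distances in a tree.

The next lemma concerns either of two isotopies $f_t$ of $\C$. The first is $\phi_t$. The second, for a periodic point $z\in\C$, is the lift of $\phi_t$ to the coordinate $\xi=\frac1{2\pi i}\log(x-\phi_tz)$. In both cases the generating vector field is Lipschitz and periodic in time. Let $m$ be an integer period, and put $f=f_m$. In the second case the vector field is also bounded and invariant under integer translations.

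Extend $f_t$ by fixing $\infty$. Let $\mathcal X$ be the space of quadruples $\bx=(x_1,\dots,x_4)$ of distinct points of $\C\cup\{\infty\}$, taken modulo simultaneous integer translation in the second case. Let $\ell_{ij}$ be the asymptotic winding rate of $x_i$ about $x_j$ under $f_t$; in this lemma it is set to $0$ if either point is $\infty$. The cross-ratio $\kappa\colon\mathcal X\to\mathcal M=\C\smallsetminus\{0,1\}$ is given by
$$
\kappa=\frac{(x_1-x_3)(x_2-x_4)}{(x_2-x_3)(x_1-x_4)},\qquad
\kappa-1=\frac{(x_1-x_2)(x_3-x_4)}{(x_2-x_3)(x_1-x_4)}.
$$

\begin{lem}\label{four}
The following hold almost everywhere for any $f$-invariant probability measure on $\mathcal X$.
\begin{itemize}
\item[(i)] Two of the numbers $\ell_{12}+\ell_{34}$, $\ell_{13}+\ell_{24}$, $\ell_{14}+\ell_{23}$ are equal.
\item[(ii)] Where the last two are equal and differ from the first, there is a measurable choice of $\log\kappa(\bx)$ whose continuation along the trajectory is the choice at $f\bx$. For this choice, the variation of $\arg\frac{\kappa-1}{\log\kappa}$ over $0\le t\le nm$ is bounded along a sequence $n\to\infty$.
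\end{itemize}
\end{lem}

\begin{proof}
The constructions below depend only on the trajectory of $\bx$, so we may assume that the measure is ergodic. Along trajectories, $\Phi=\frac1{2\pi}(\arg\kappa,\arg(\kappa-1))$ has bounded derivative. Its asymptotic rate of change is
$$
(u,v)=(\ell_{13}+\ell_{24}-\ell_{14}-\ell_{23},\ \ell_{12}+\ell_{34}-\ell_{14}-\ell_{23}).
$$
We may assume that $(u,v)\neq(0,0)$.

\smallskip\noindent\emph{Step 1: a line in the Farey tree.}
The real axis cuts $\mathcal M$ into two ideal triangles. They lift to the Farey tessellation of the universal cover $\mathbb H$, whose dual graph is a trivalent tree. Lift the path $t\mapsto\kappa(f_t\bx)$, $t\in\R$, to $\mathbb H$. Let $p_n$ be the triangle it occupies at time $nm$, where edges are assigned to the triangles lying over the upper half-plane.

The function $\Phi$ on $\mathbb H$ has bounded oscillation on each triangle. It is constant on each edge, and its values on two edges of a triangle are at distance at least $\frac12$. So passing from one edge to another takes a definite time, and the distance from $p_n$ to $p_{n+1}$ in the tree is at most a constant $b$. By the ergodic theorem, a suitable multiple of $\langle\Phi,(u,v)\rangle$ gives a Lipschitz function $h$ on the tree with $h(p_n)/n\to1$ as $n\to\pm\infty$.

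Thus $p_n$ leaves every finite set, and converges to ends $\partial_\pm$ as $n\to\pm\infty$. Moreover:
\begin{itemize}
\item[$(*)$] each vertex of the ray from $p_n$ to $\partial_+$ (resp.\ $\partial_-$) is within distance $b$ of some $p_j$ with $j\ge n$ (resp.\ $j\le n$).
\end{itemize}
So $h\to\pm\infty$ along rays to $\partial_\pm$, and the two ends are distinct. Let $\mathcal L$ be the line from $\partial_-$ to $\partial_+$. It turns left or right at each vertex. Call a vertex a \emph{switch} if its turn differs from the preceding one.

\smallskip\noindent\emph{Step 2: there are no switches.}
Define the \emph{time} of a vertex of $\mathcal L$ to be the least $n$ such that $p_n$ is within distance $b$ of it. Replacing $\bx$ by $f\bx$ shifts the set of times of switches by $-1$. By ergodicity, this set is either almost surely empty or almost surely of positive density. Suppose the latter.

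Let $n$ be large. On vertices with time in $(0,n/2]$ we have $h\le(\frac12+o(1))n$. By $(*)$, these vertices lie neither on the ray from $p_n$ to $\partial_+$ nor on the ray from $p_0$ to $\partial_-$. So they lie on the segment $[p_0,p_n]$. This segment therefore has at least $cn$ switches, for some $c>0$.

Now take arbitrarily large $n$ for which $f^n\bx$ is close to $\bx$. Closing up the path gives an element $g_n$ of $\pi_1(\mathcal M)=\Gamma(2)/\{\pm1\}\subset PSL_2(\Z)$, with $g_np_0$ equal or adjacent to $p_n$. Up to bounded factors, $g_n$ is the word in
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$
which records the turns of $[p_0,p_n]$. So its norm is exponentially large in $n$.

On the other hand, $\pi_1(\mathcal M)$ is the pure mapping class group of the sphere punctured at $x_1,\dots,x_4$. Up to inversion, $g_n$ is represented by $f^n$, followed by a translation in the second case, and then by a small correction supported near the four points. The entries of $g_n$ are, up to sign, half the geometric intersection numbers $i(g_n\gamma_j,\gamma_k)$ for two fixed smooth simple closed curves $\gamma_1,\gamma_2\subset\C$; see \cite[\S2.2]{fm}. Any curve in the class $g_n\gamma_j$ meets each parallel copy of $\gamma_k$ at least $i(g_n\gamma_j,\gamma_k)$ times. So its length inside a fixed compact annular neighborhood of $\gamma_k$ is at least a constant times this number.

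Hence the $\phi$-iterates of a fixed smooth curve in $S^2$ have exponentially growing length along a subsequence. In the second case we use here that the projection to $S^2$ is a local diffeomorphism invariant under integer translations. This contradicts Yomdin's theorem.

\smallskip\noindent\emph{Step 3: conclusion.}
Since $\mathcal L$ always turns the same way, its triangles share an ideal vertex. This vertex lies over a puncture $p\in\{0,1,\infty\}$, which is almost surely constant. Let $\mathfrak c(\bx)$ be the projection to $\mathcal M$ of the geodesic from this vertex to the lift of $\kappa(\bx)$. As a path issuing from $p$, $\mathfrak c(f\bx)$ is homotopic to $\mathfrak c(\bx)$ followed by the trajectory.

Let $F$ be a holomorphic germ at $p$, with $F(p)\ne0$, which continues without zeros along all paths in $\mathcal M$. Continuing $\arg F$ along $\mathfrak c(\bx)$ defines a measurable real function of $\bx$. Its increments along an orbit are the variations of $\arg F$. By Poincar\'e recurrence, these are bounded along a subsequence.

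For $p=0,1,\infty$ take $F=\kappa-1$, $\kappa$, $(\kappa-1)/\kappa$ respectively. We get $v=0$, $u=0$, $u=v$ respectively, which proves (i). In the situation of (ii) we have $u=0\neq v$, so $p=1$. Continue the principal branch of $\log\kappa$ along $\mathfrak c(\bx)$, and take $F=(\kappa-1)/\log\kappa$.
\end{proof}

\begin{lem}\label{hidden}
Let $z\in\C$ be periodic and let $\mu$ be a $\phi$-invariant probability measure. For $\mu\times\omega$-almost every pair of points $x,y\in\C\smallsetminus\{z\}$ with $\rho_z(x)=\rho_z(y)\notin\Q$, we have $\ell(x,y)=\rho_z(x)$.
\end{lem}

\begin{proof}
Suppose that the set $\mathcal E$ of such pairs with $\ell(x,y)\ne\rho_z(x)$ has positive measure. The points in these pairs are not periodic, and we may discard pairs lying on a single orbit. Let $\phi^m$ fix $z$. Let $f_t$ be the lifted isotopy, let $f=f_m$, and write $\tilde\ell$ for the winding rates of $f_t$.

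Apply Lemma \ref{four}(ii) to $\phi_t$ and the quadruples $(x,y,z,Q)$, for which $\kappa=\frac{x-z}{y-z}$. Call lifts $\tilde x,\tilde y$ \emph{matched} if $2\pi i(\tilde x-\tilde y)$ is the chosen value of $\log\kappa$. Matched lifts are unique up to simultaneous translation, and $f$ takes matched lifts to matched lifts. So the measure on $\mathcal E$ lifts to a finite invariant measure on matched pairs modulo translation. By the ergodic theorem and the last assertion of Lemma \ref{four},
$$
\tilde\ell(\tilde x,\tilde y)=\ell(x,y)-\rho_z(y)\neq0
$$
for almost every matched pair.

By Poincar\'e recurrence for $\phi^m\times\mathrm{id}$, there is $j\ge1$ such that $(\phi^{mj}x,y)\in\mathcal E$ for a set of $(x,y)\in\mathcal E$ of positive measure. This set is invariant under $\phi^m\times\phi^m$. On it, if $\tilde x$ is matched with $\tilde y$, then so is $f^j\tilde x+k$ for an integer $k$ which is invariant as a function of $(x,y)$. Pass to a typical ergodic component. Then $k$ and $c=\rho_z(x)$ are constant.

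Put $G=f^j+k$, and define distinct points $\xi_{2n}=G^n\tilde x$ and $\xi_{2n+1}=G^n\tilde y$ for $n\in\Z$. The numbers $e_{ab}=\tilde\ell(\xi_a,\xi_b)$ are almost surely constant. They satisfy $e_{a+2,b+2}=e_{ab}$, and both $e_{01}$ and $e_{12}$ are nonzero.

We claim that $e_{ab}\to0$ as $|a-b|\to\infty$. It suffices to consider $a\in\{0,1\}$ and $b\to+\infty$. The real parts of $G^n\tilde x$ and $G^n\tilde y$ grow at the rate $jmc+k$, which is nonzero because $c$ is irrational. So $|\xi_a-\xi_b|\to\infty$ almost surely. The winding of a pair over one period is bounded, and it tends to zero as their distance grows, since the vector field is bounded. Its mean is $me_{ab}$, so the claim follows by dominated convergence.

Join $a,b\in\Z$ by an edge if $|e_{ab}|\ge\min(|e_{01}|,|e_{12}|)$. This graph is connected and its edges have bounded length, so it has infinite diameter. Take four consecutive vertices of a shortest path and rename them $1,2,3,4$. Each of $|e_{12}|,|e_{23}|,|e_{34}|$ then exceeds each of $|e_{13}|,|e_{14}|,|e_{24}|$.

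Apply Lemma \ref{four}(i) for $f_t$ to each triple of these points together with $\infty$. Two of the three rates in each triple agree. This forces
$$
e_{12}=e_{23}=e_{34}=e,\qquad e_{13}=e_{14}=e_{24}=e',
$$
with $e\neq e'$. The three sums for the quadruple itself are then $2e$, $2e'$ and $e+e'$. They are distinct, contrary to Lemma \ref{four}(i).
\end{proof}

\subsection{From invariant measures to periodic orbits}

\begin{prop}\label{approx}
For every ergodic $\mu$, the number $a(\mu)$ is a limit of mean actions of periodic orbits.
\end{prop}

\begin{proof}
We may assume that $\mu$ has no atoms. There are countably many periodic points, and countably many annuli in Theorem \ref{fh}(ii). So by \eqref{actwind}, the ergodic theorem and Lemma \ref{hidden}, we can fix a recurrent nonperiodic point $x$ with the following properties.
\begin{itemize}
\item[(1)] $\ell(x,y)$ exists for $\omega$-almost every $y$, and $a(\mu)=\int\ell(x,y)\,\omega(y)$.
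\item[(2)] If $z\in\C$ is periodic and $\rho_z(x)\notin\Q$, then $\ell(x,y)=\rho_z(x)$ for $\omega$-almost every $y$ with $\rho_z(y)=\rho_z(x)$.
\item[(3)] Each set $U\cap\{m\rho_z\in\Z\}$ containing $x$, with $U$ one of these annuli and $z$ periodic, has positive $\mu$-measure.
\end{itemize}
It suffices to find periodic points $w\in\C$ for which
$$
\delta(w)=\int|\ell(x,y)-\rho_w(y)|\,\omega(y)
$$
is arbitrarily small.

Let $U_m$ be the annulus of Theorem \ref{fh}(ii) for $\phi^m$ which contains $x$. Let $B_m\subset\C$ be the disc obtained by adding to it the complementary component which does not contain $Q$. The map $\phi$ permutes the maximal annuli of $\phi^m$, so any two iterates of $B_m$ are nested or disjoint. Being periodic, they are in fact equal or disjoint.

\smallskip\noindent\emph{Case 1: $\inf_m\omega(B_m)=0$.}
Choose a periodic point $w\in B_m$. By \eqref{cross}, $\ell(x,y)=\rho_w(y)$ for almost every $y\notin B_m$. So $\delta(w)\le2C\omega(B_m)$, and we are done.

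\smallskip\noindent\emph{Case 2: $\inf_m\omega(B_m)>0$.}
The periods of the discs $B_m$ are then bounded, so some $\phi^{m_0}$ preserves all of them. We claim that $\rho_z(x)$ is irrational for one of the finitely many fixed points $z\in\C$ of $\phi^{m_0}$. If not, choose a multiple $m$ of $m_0$ with $m\rho_z(x)\in\Z$ for all of them. One such $z$ lies in $B_m$, and it is not in $U_m$. So $U_m$ separates $z$ from $Q$. By (3) and Lemma \ref{atk}, $\phi^m$ has a fixed point in $U_m$, a contradiction.

Fix such a $z$, and write $\rho=\rho_z$ and $c=\rho(x)\notin\Q$. If $\rho$ is constant, then $\delta(z)=0$ by (2). Assume that it is not. For $\eps>0$, let $V$ be the component of $\{|\rho-c|<\eps\}$ containing $x$. Like every component of an invariant open set of an iterate of $\phi$, it is periodic. Let $\widehat V$ be the union of $V\smallsetminus\{z,Q\}$ with those of its complementary components which contain neither $z$ nor $Q$. This periodic set is either a disc or an annulus separating $z$ from $Q$. Since $c$ is irrational, Lemma \ref{disc}(a) excludes the disc.

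We have $|\rho-c|\le\eps$ on $\widehat V$. Otherwise one of the added components would contain a component $V'$ of $\{|\rho-c|>\eps\}$. Then $V'$ would not separate $z$ from $Q$, so filling it in would give a periodic disc in $\C\smallsetminus\{z\}$. By Lemma \ref{disc}(a), $\rho$ would be constant on $\overline{V'}$. This is impossible, since $|\rho-c|=\eps$ on $\partial V'$.

The function $\rho$ is not constant on $V$, as otherwise $V$ would be closed. So it takes on $V$ a rational value $c'$ different from $\rho(z)$ and $\rho(Q)$. The set $V\cap\rho^{-1}(c')$ is a compact periodic subset of $\widehat V$, and it carries an invariant measure of an iterate of $\phi$. By Lemma \ref{atk}, there is a periodic point $w\in\widehat V$.

Let $E_z$ and $E_Q$ be the complementary components of $\widehat V$ containing $z$ and $Q$. For almost every $y$ the following hold.
\begin{itemize}
\item If $y\in E_Q$, then $\ell(x,y)=\rho_w(y)$, by \eqref{cross} for the disc $S^2\smallsetminus E_Q$.
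\item If $y\in E_z$, then $\ell(x,y)=c$ and $\rho_w(y)=\rho(w)$, by \eqref{cross} for the disc $S^2\smallsetminus E_z$ with $x'=Q$ and $y'=z$.
\item If $\rho(y)=c$, then $\ell(x,y)=c$ by (2). By Lemma \ref{four}(i) for $(w,y,z,Q)$, two of the numbers $\rho_w(y)$, $\rho(w)$, $c$ agree. Since $\rho(w)$ is rational, $\rho_w(y)\in\{c,\rho(w)\}$.
\end{itemize}
In each case $|\ell(x,y)-\rho_w(y)|\le\eps$. All remaining points $y$ satisfy $0<|\rho(y)-c|\le\eps$. Hence
$$
\delta(w)\le\eps+2C\,\omega\big(\{0<|\rho-c|\le\eps\}\big),
$$
which tends to zero with $\eps$.
\end{proof}

\subsection{The end of the proof}
By Propositions \ref{count} and \ref{approx}, the mean actions of all ergodic measures lie in an interval of length $\frac{\pi^2}6\tau(\phi)$. Proposition \ref{hofer} now gives \eqref{ineq1}.

Suppose that $\phi$ has at least three fixed points. There are finitely many, and their Lefschetz indices sum to $2$. So one of them, say $Q$, has index different from $1$. Then $\det(I-D\phi_Q)\le0$, so the eigenvalues of $D\phi_Q$ are real and positive. Hence $\alpha\in\Z$ and $\CC_\alpha=\{\mathrm{id}\}$. This gives \eqref{ineq2} and completes the proof of Theorem \ref{main}. \qed

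\begin{proof}[Proof of Corollary \ref{zero}]
Since $N_{\phi^k}(T)\le kN_\phi(kT)$, we have $\tau(\phi^k)=0$ for all $k\ge1$. In particular, no iterate is the identity. By \eqref{ineq2}, each iterate has at most two fixed points. So two fixed points $P$ and $Q$ of $\phi$ are its only periodic points. If either had a rational mean index, then \eqref{ineq1} for a suitable iterate would give $\|\phi^k\|=0$. So both mean indices are irrational, and both points are nondegenerate and elliptic.

Proposition \ref{count}, applied to $\{P\}$ and $\{Q\}$ in both orders, gives $\rho_P\equiv\alpha$. Evaluating at $P$ and using Section \ref{index}, we get $\Delta(P)+\Delta(Q)=0\bmod4$. The last assertion is \eqref{ineq1}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\subsection{Breaking resonant circles}
A \emph{twist annulus} of period $q$ for $\psi$ is an annulus $U$ such that $U,\dots,\psi^{q-1}(U)$ are disjoint, $\psi^q(U)=U$, and in some symplectic coordinates on $U$
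$$
\psi^q(I,\theta)=(I,\theta+h'(I)),\qquad h''\ne0 .
$$
Its \emph{interval} $J$ is the range of $h'$. Each reduced fraction $p/k\in J$ gives a \emph{resonant circle} of points of period $qk$. Call $\psi$ \emph{elementary} if it has finitely many twist annuli, with disjoint orbits, outside of whose orbits there are only finitely many periodic points, each hyperbolic or irrationally elliptic.

\begin{lem}\label{break}
Let $\psi$ be elementary, with periods $q_i$ and intervals $J_i$, and let $\eps>0$. Arbitrarily $C^\infty$-close to $\psi$ there is a Hamiltonian diffeomorphism $\phi$, all of whose iterates are nondegenerate, with
$$
\limsup_{T\to\infty}\frac{N_\phi(T)}{T^2}\le\frac6{\pi^2}\sum_i\frac{|J_i|}{q_i^2}+\eps .
$$
It keeps the isolated periodic orbits of $\psi$, and has two orbits of period $q_ik$ for each reduced fraction $p/k\in J_i$.
\end{lem}

\begin{proof}
We first break a single resonant circle, say $I=0$, with $h'(0)=p/k$. Write $\psi^q=\phi^1_g\circ R_{p/k}$ on $U$, where $g(I)=h(I)-h(0)-pI/k$. Assume that $g''>0$; the other case is obtained by changing signs. Take a cutoff function $\chi(I)$ equal to $1$ near $0$, and for small $\delta>0$ put
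$$
g_\delta=g(I)+\delta\chi(I)(1-\cos2\pi k\theta).
$$
The map $\phi^1_{g_\delta}\circ\phi_g^{-1}$ is compactly supported in $U$. Composing $\psi$ with it changes the return map to $\phi^1_{g_\delta}\circ R_{p/k}$, whose two factors commute.

The $k$ minima of $g_\delta$ form one orbit, which is irrationally elliptic for generic $\delta$. The $k$ saddles form one hyperbolic orbit. Their separatrices contain no periodic points, and bound $k$ islands which are permuted cyclically. Let $\mathcal T$ be the period of the flow of $g_\delta$, as a function of the level. It tends to infinity at the separatrices. We check that its derivative never vanishes.

On essential level curves inside $\{\chi=1\}$ we have $\mathcal T=\int d\theta/|g'(I)|$, which has negative derivative because $g''>0$. The other essential level curves stay away from $I=0$, and there the twist persists for small $\delta$. In an island, write $g=u^2/2$ with $dI/du=c_0+u\,r(u)$, where $c_0>0$ and $r$ is smooth. Put $u=\sqrt\delta\,v$. On the curve $v^2/2+1-\cos2\pi k\theta=e$, where $0<e<2$,
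$$
\sqrt\delta\,\mathcal T=c_0\mathcal T_0(e)+\sqrt\delta\oint r(\sqrt\delta\,v)\,d\theta,\qquad \mathcal T_0(e)=\oint\frac{d\theta}v .
$$
The derivative in $e$ of the second term is $\delta\oint r'(\sqrt\delta\,v)\,d\theta/v=O(\delta)\mathcal T_0$. The pendulum period $\mathcal T_0$ is a positive multiple of $\sum_{n\ge0}\binom{2n}{n}^2(e/32)^n$, and comparing coefficients gives $\mathcal T_0'\ge\mathcal T_0/8$. So $\mathcal T'>0$ for small $\delta$.

The new map is therefore elementary. The resonant circle has been replaced by two orbits of period $qk$. The annulus $U$ has been replaced by two twist annuli of period $q$, whose intervals are the components of $J\smallsetminus\{p/k\}$, and by one \emph{new} twist annulus of period $qk$. The interval of the new annulus has $0$ as an endpoint and has length $O(\sqrt\delta)$. In particular, its resonant circles have period greater than $qk$.

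Now repeat this, always breaking a resonant circle of least period, and let $l_n$ be the length of the $n$th new interval. The least period of the remaining circles tends to infinity. At each stage, the orbits of smaller period are finite in number and nondegenerate, and later perturbations are supported away from them. If the perturbations decrease fast enough, the maps converge in $C^\infty$ to a map $\phi$ which has no further orbits of these periods, and $\sum l_n<\eps/2$.

The periodic orbits of $\phi$ are thus the isolated orbits of $\psi$, together with exactly two for each rational number in each original or new interval. The interval $J_i$ contributes $(\frac6{\pi^2}|J_i|+o(1))(T/q_i)^2$ orbits to $N_\phi(T)$. The $n$th new interval has $0$ as an endpoint, so it contributes at most $2\sum_{k\le T}kl_n\le2l_nT^2$. This gives the stated bound.
\end{proof}

\subsection{Two examples}
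Maps which are $C^\infty$-close are close in Hofer's metric, so it remains to choose suitable elementary maps. Let $\eps'>0$ be small.

For (i), let $\psi$ be generated by a function $h(s)$ with $h''>0$ and $\int_0^1|h'-w|\,ds<\eps'$, such that $h'(0)\in(-\eps',0)$ and $h'(1)\in(w,w+\eps')$ are irrational. This map is elementary. It has one twist annulus, of period one, whose interval contains $0$ and has length less than $w+2\eps'$. Also $d(\psi,R_w)<\eps'$.

The rotation $R_w$ is generated by $ws$, and it displaces the disc $\{0<s<1,\ 0<\theta<w\}$ of area $w$. So $\|R_w\|=w$ by the sharp energy-capacity inequality \cite{u10}. Lemma \ref{break} now gives the required map $\phi$. It fixes the two poles and the two points coming from $0\in J$.

For (ii), let $R(s,\theta)=(1-s,-\theta)$, a rotation of order two. Choose $h(s)=h(1-s)$ with $h''>0$, $h'(1)=1$ and $h(1)-h(\frac12)>\frac12-\eps'$. Put
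$$
K=h(s)+\delta\chi(s)(1-\cos2\pi\theta),
$$
where $\chi$ is a symmetric cutoff function equal to $1$ near $s=\frac12$ and $\delta>0$ is small. This is an $R$-invariant Morse function with one minimum, one saddle, and maxima at the two poles. For small generic $t>0$, let $\psi=R\circ\phi^t_K$.

By the computation in Lemma \ref{break}, $\psi$ is elementary. The regions between the poles and the separatrices are exchanged, and give a twist annulus of period two with interval of length $2t$. The island gives a twist annulus of period one with interval of length $O(t\sqrt\delta)$. So for small $\delta$,
$$
\sum|J_i|/q_i^2\le t(\tfrac12+\eps').
$$

Usher's boundary depth is invariant under conjugation and $1$-Lipschitz for $d$ \cite{u13}. It vanishes on irrational rotations, whose Floer differential is zero, and hence on every $\CC_\alpha$. For small $t$, the Floer complex of $\psi^2=\phi^{2t}_K$ is the Morse complex of $2tK$ with Novikov coefficients. Its boundary depth is the difference between the maximum and saddle values of $2tK$, which is at least $2t(\frac12-2\eps')$. So for every conjugate $R'$ of a rotation,
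$$
d(\psi,R')\ge\tfrac12\,d(\psi^2,R'^2)\ge t(\tfrac12-2\eps').
$$
Apply Lemma \ref{break}, with both the error term and the Hofer distance to $\psi$ less than $\eps't$. For small $\eps'$, the resulting map $\phi'$ satisfies the upper bound in (ii). The positivity in (ii) follows from \eqref{ineq1}. This completes the proof of Theorem \ref{sharp}. \qed

\end{document}
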